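\documentclass[fleqn,11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}

\newcounter{para}[section]
\renewcommand{\thepara}{\thesection.\arabic{para}}
\newcommand{\para}{\par\medskip\noindent\refstepcounter{para}\textbf{\thepara.}\ }
\newtheorem{Theorem}[para]{Theorem}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\def\HH{H\!H}
\def\HC{H\!C}
\def\C{{\mathbb C}}
\def\sH{{\mathsf H}}
\def\sU{{\mathsf U}}
\def\Z{\mathscr{Z}}
\def\CC{\mathscr{C}}
\def\cS{\mathcal{S}}
\def\cA{\mathcal{A}}
\def\cJ{\mathcal{J}}
\def\cN{\mathcal{N}}
\let\ot\otimes
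\def\lot{\otimes^{\mathbf L}}
\let\bu\bullet

\title{Algebra structure on the Hochschild cohomology of symplectic
reflection algebras at every value of the parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For a finite group $G\subset\Sp_{2n}(\C)$, the symplectic reflection
algebras $\sH_c$ deform the crossed product of the Weyl algebra $A_n$ by
$G$, and their spherical subalgebras $\sU_c$ deform $A_n^G$. We prove that,
for \emph{every} $c$, the algebra $\HH^\bu(\sH_c)$ is isomorphic to the
graded algebra $\gr\Z G$ associated to the center of $\C G$. This was shown
by Su\'arez-\'Alvarez for $c=0$ and by Etingof and Ginzburg for very general
$c$. We lift the isomorphism to cochains, so that the Hochschild complex is
formal as a homotopy Gerstenhaber algebra. Finally, we show that the
resulting map $\gr\Z G\to\HH^\bu(\sU_c)$ is an isomorphism exactly when
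$\sU_c$ has finite global dimension.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\para We work over the field $\C$ of complex numbers.

\para Let $(V,\nu)$ be a symplectic vector space of dimension $2n$. The Weyl
algebra $A_n$ is generated by $V$, with relations $[x,y]=\nu(x,y)$, and any
finite subgroup $G\subset\Sp(V)$ acts on it. Each $g\in G$ determines a
$\nu$-orthogonal decomposition $V=V^g\oplus V_g$, where $V^g$ and $V_g$ are
the kernel and the image of $1-g$. We write $\pi_g$ for the projection onto
$V_g$, and put
  \[
  d(g)=\dim V_g,\qquad \nu_g(x,y)=\nu(\pi_gx,\pi_gy).
  \]
The spans of the sets $\{g:d(g)\leq p\}$ form an algebra filtration on
$\C G$. We denote by $\gr\Z G$ the graded algebra associated to the induced
filtration on the center $\Z G$.

Alev, Farinati, Lambre and Solotar \cite{AFLS} found the dimensions of the
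Hochschild cohomology groups of $A_n^G$. Su\'arez-\'Alvarez \cite{SA} then
determined the product, obtaining isomorphisms of graded algebras
  \begin{equation}\label{eq:SA}
  \HH^\bu(A_n^G)\cong\HH^\bu(A_n\rtimes G)\cong\gr\Z G.
  \end{equation}

\para Both algebras in \eqref{eq:SA} belong to families, introduced by
Etingof and Ginzburg \cite{EG}. Let $\cS=\{s\in G:d(s)=2\}$, and let
$c:\cS\to\C$ be invariant under conjugation. The \emph{symplectic reflection
algebra} $\sH_c$ is the quotient of $TV\rtimes G$ by the relations
  \begin{equation}\label{eq:rel}
  [x,y]=\kappa(x,y):=\nu(x,y)+\sum_{s\in\cS}c_s\,\nu_s(x,y)\,s,
  \qquad x,y\in V.
  \end{equation}
It is filtered, with $G$ in degree $0$ and $V$ in degree $1$, and
$\gr\sH_c=SV\rtimes G$ by \cite[Theorem 1.3 and the remark following it]{EG}.
Its \emph{spherical subalgebra} is $\sU_c=e\sH_ce$, where
$e=|G|^{-1}\sum_{g\in G}g$. Thus $\sH_0=A_n\rtimes G$ and $\sU_0\cong A_n^G$.

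The parameter $c$ is \emph{spherical} if $\sH_ce\sH_c=\sH_c$. By a theorem of
Bezrukavnikov \cite[Theorem 5.5]{E}, this happens if and only if $\sU_c$ has
finite global dimension. The value $c=0$ is spherical, since $A_n\rtimes G$
is simple.

\para Etingof and Ginzburg \cite[Theorem 1.8(i)]{EG} extend \eqref{eq:SA} to
very general parameters: given $c$, one has
$\HH^\bu(\sH_{c/t})\cong\gr\Z G$ for all $t\in\C^\times$ outside an
unspecified countable set. This gives no information at the special
parameters, such as those where $\sH_c$ has finite dimensional modules or
fails to be simple.

We know of two results which reach such parameters. Konstein and Tyutin
\cite{KT} determine the traces on $\sH_c$ for all $c$, when $G$ is generated
by $\cS$; by duality, this gives the top group $\HH^{2n}(\sH_c)$. Bellamy,
Dodd, McGerty and Nevins \cite[Proposition 5.17, Example 5.18]{BDMN} use a
symplectic resolution of $V/G$ to compute $\HH^\bu(\sH_c)$ as a graded vector
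space, when $G$ is the wreath product of a cyclic group with $S_n$ and $c$ is
spherical.

\para We remove all restrictions on $G$ and $c$, and we also describe the
structure present on cochains. The Hochschild complex $\CC^\bu(A)$ of an
algebra $A$ carries, besides its differential $\delta$ and the cup product,
the \emph{braces}
  \[
  f\{f_1,\dots,f_r\}(a_1,a_2,\dots)
  =\sum\pm f(a_1,\dots,f_1(\dots),\dots,f_r(\dots),\dots),\qquad r\geq1,
  \]
where the sum is over the ways of inserting $f_1,\dots,f_r$, in this order,
as arguments of $f$. These operations, of degree $-r$, make $\CC^\bu(A)$ a
\emph{homotopy Gerstenhaber algebra} \cite{GV}; the signs will play no role.
We regard the commutative algebra $\gr\Z G$ as a homotopy Gerstenhaber
algebra with zero differential and zero braces. Our result is the following.

\begin{Theorem}\label{thm}
Let $G\subset\Sp(V)$ be a finite subgroup, and let $c:\cS\to\C$ be any
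function invariant under conjugation.
\begin{enumerate}
\item[(i)] There is a canonical isomorphism of graded algebras
$\Phi:\gr\Z G\to\HH^\bu(\sH_c)$.

\item[(ii)] It is induced by quasi-isomorphisms of homotopy Gerstenhaber
algebras
  \[
  \gr\Z G\longleftarrow D'\longrightarrow\CC^\bu(\sH_c).
  \]

\item[(iii)] The composition of $\Phi$ with the restriction map
$\HH^\bu(\sH_c)\to\HH^\bu(\sU_c)$ is an isomorphism if and only if $c$ is
spherical, and then \textup{(ii)} holds also with $\sU_c$ in place of
$\sH_c$. If $c$ is not spherical and $\sH_c/\sH_ce\sH_c$ has
Gel'fand-Kirillov dimension $2n-k$, the composition is still bijective in
degrees at most $k-2$.
\end{enumerate}
\end{Theorem}

\para Part (i) says that the exceptional set of Etingof and Ginzburg is
empty. Parts (ii) and (iii) strengthen \eqref{eq:SA} already for $c=0$: the
algebra $\gr\Z G$ is a model for the whole Hochschild complex of $A_n^G$ with
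its braces, and not only for its cohomology. In particular, that complex has
no non-trivial Massey products.

The cocycles we use are, up to scalars, those of \cite{SA}. To show that they
give a basis for every $c$, we use the spectral sequence of the filtration of
$\sH_c$, in the manner of Brylinski \cite{Br}. The point is that its first
differential depending on $c$ is triangular, with the de Rham differential on
the diagonal. This rests on a lemma of linear algebra which Konstein and
Tyutin \cite{KT} used to study traces. The necessity in (iii) is of a
different nature, and combines cyclic homology with Losev's description
\cite{Lo} of the completions of $\sH_c$.

\para Section \ref{sect:mult} sets up a small complex which computes
$\HH^\bu(\sH_c)$ with its product. Parts (i) and (ii) are proved in section
\ref{sect:comp}, and part (iii) in section \ref{sect:sph}. The last section
contains consequences and examples.

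%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The multiplicative structure on $\HH^\bu(\sH_c)$}
\label{sect:mult}

\para We fix $G$ and $c$, and write $\sH=\sH_c$, $\sU=\sU_c$ and $R=\C G$. The
filtration of $\sH$ is denoted by $\sH_{\leq m}$. Since
$\gr\sH=SV\rtimes G$, the algebra $\sH$ is Noetherian and has finite global
dimension.

Put $\bar\sH=\sH/R$. As $R$ is separable, the normalized relative bar complex
  \[
  B_p=\sH\ot_R\bar\sH^{\ot_Rp}\ot_R\sH
  \]
is a projective resolution of the bimodule $\sH$. Hence
$D=\Hom_{\sH^e}(B,\sH)$ is a subcomplex of $\CC^\bu(\sH)$ whose inclusion is a
quasi-isomorphism. We have $D^0=\sH^G$, where $G$ acts by conjugation. For
$p>0$, $D^p$ consists of the cochains which are $R$-balanced, are $R$-linear
on both sides, and vanish when an argument lies in $R$. It is clear from this
description that $D$ is closed under cup products and braces.

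\para\label{p:res} If $f\in D^p$ with $p>0$, then $f$ takes arguments in $\sU$
to a value in $\sU$. Setting also $\res f=fe$ for $f\in D^0$, we obtain a map
  \[
  \res:D\to\CC^\bu(\sU).
  \]
It commutes with $\delta$, cup products and braces. When cochains of degree
zero are involved, this holds because $e$ commutes with $\sH^G$ and with
$\sU$, and so can be moved through all the arguments of a balanced cochain.

On cohomology, $\res$ is the map
$\Ext^\bu_{\sH^e}(\sH,\sH)\to\Ext^\bu_{\sU^e}(\sU,\sU)$ induced by the exact
functor $X\mapsto eXe$, since the evident map from the bar resolution of
$\sU$ to $eBe$ lifts the identity of $\sU$. This is the restriction map of
the theorem.

\para\label{p:koszul} The $R$-bimodule $\bar\sH$ contains $V\ot R$, so
antisymmetrization embeds $\Lambda^pV\ot R$ in $\bar\sH^{\ot_Rp}$. Let
  \[
  K_p=\sH\ot_R(\Lambda^pV\ot R)\ot_R\sH\subset B_p.
  \]
By \eqref{eq:rel}, $xy$ and $yx$ have the same image in $\bar\sH$ for
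$x,y\in V$. The inner faces of the bar differential therefore vanish on
$K_p$, and $K$ is a subcomplex of $B$, with the usual Koszul differential.

Filter $K$ and $B$ by total degree. Then $\gr B$ is the normalized relative
bar resolution of $SV\rtimes G$, and $\gr K$ is the Koszul bimodule resolution
of $SV$ tensored with $\C G$. Thus the augmented complexes $K\to\sH$ and
$B\to\sH$ are exact in each filtration degree. Their terms are induced from
filtered $R$-bimodules, which are projective and whose filtrations split,
because $R^e$ is semisimple. All the liftings in the comparison theorem for
projective resolutions can then be chosen to preserve filtrations. We conclude
that \emph{the inclusion $K\to B$ is a filtered homotopy equivalence.}

\para Let $C=\Hom_{\sH^e}(K,\sH)$, so that $C^p=(\Lambda^pV^*\ot\sH)^G$. If
$(v_i)$ and $(\xi^i)$ are dual bases of $V$ and $V^*$, the differential of $C$
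is the restriction to the invariants of the operator
  \begin{equation}\label{eq:diff}
  \partial(\alpha\ot a)=\sum_i\xi^i\wedge\alpha\ot[v_i,a]
  \end{equation}
on $\Lambda V^*\ot\sH$. The inclusion $K\to B$ induces a quasi-isomorphism
$\rho:D\to C$, with
  \[
  (\rho f)(v_1,\dots,v_p)
  =\sum_{\sigma\in S_p}\sgn(\sigma)\,f(v_{\sigma(1)},\dots,v_{\sigma(p)}).
  \]
Grouping permutations according to shuffles, we see that $\rho$ takes the cup
product to the product
$(\alpha\ot a)(\beta\ot b)=\alpha\wedge\beta\ot ab$. Hence
$\HH^\bu(\sH)\cong H^\bu(C)$ as algebras.

\para\label{p:weight} For $w\in\mathbb Z$, let $W_wD^p$ be the space of those
$f\in D^p$ such that
  \[
  f(\sH_{\leq m_1},\dots,\sH_{\leq m_p})\subset\sH_{\leq m_1+\dots+m_p+w}
  \qquad\text{for all $m_1,\dots,m_p$,}
  \]
and let $W_wC^p=(\Lambda^pV^*\ot\sH_{\leq p+w})^G$. These are the subcomplexes
of maps which raise the filtration by at most $w$. The indices $w$ add under
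cup products and braces. By \ref{p:koszul},
  \begin{equation}\label{eq:Wqis}
  \text{$\rho:W_wD\to W_wC$ is a quasi-isomorphism for every $w$.}
  \end{equation}
We also note that
  \begin{equation}\label{eq:Wzero}
  W_wC^p=0\qquad\text{if $w<-p$.}
  \end{equation}

\para For a bimodule $X$, contraction with a volume element of $V$, which is
$G$-invariant, gives isomorphisms
  \[
  \Hom_{\sH^e}(K_p,X)=(\Lambda^pV^*\ot X)^G
  \cong(\Lambda^{2n-p}V\ot X)_G=X\ot_{\sH^e}K_{2n-p}.
  \]
They turn exterior multiplication by $\xi^i$ into contraction with $\xi^i$,
and so commute with the differentials up to signs depending only on $p$. We
recover the well-known duality
  \begin{equation}\label{eq:dual}
  H^j(\sH,X)\cong H_{2n-j}(\sH,X),
  \end{equation}
which is natural in $X$ and holds also for complexes of bimodules.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Explicit computations}
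\label{sect:comp}

\para Let $g,h\in G$. The identity $1-gh=(1-g)h+(1-h)$ shows that
$V_{gh}\subset V_g+V_h$. If $V_g\cap V_h=0$, it also shows that a vector fixed
by $gh$ is fixed by $h$ and by $g$, so that $V^{gh}=(V_g+V_h)^\perp$.
Therefore
  \begin{equation}\label{eq:add}
  d(gh)=d(g)+d(h)\iff V_g\cap V_h=0,
  \end{equation}
and in that case $V_{gh}=V_g\oplus V_h$.

Suppose now that $s\in\cS$ and that $\nu_s$ does not vanish identically on
$V^g\times V^g$. Since $\dim V_s=2$, we have $\pi_s(V^g)=V_s$. If
$x\in V_s\cap V_g$, then $\nu(x,\pi_sy)=\nu(x,y)=0$ for all $y\in V^g$, and so
$x=0$. By \eqref{eq:add}, we obtain the lemma of \cite[\S2]{KT}:
  \begin{equation}\label{eq:KT}
  x,y\in V^g,\quad\nu_s(x,y)\neq0\quad\Longrightarrow\quad d(sg)=d(g)+2.
  \end{equation}

\para\label{p:omega} The eigenvalues of $g$ on $V_g$ can be grouped in pairs
$\zeta,\bar\zeta$, so $\Delta_g=\det(1-g|_{V_g})$ is a positive real number.
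We put
  \[
  \vol_g=\frac{\nu_g^{\,d(g)/2}}{(d(g)/2)!},\qquad
  \omega_g=\Delta_g^{1/2}\vol_g\in\Lambda^{d(g)}V^*.
  \]
Clearly $h\omega_g=\omega_{hgh^{-1}}$. We claim that
  \begin{equation}\label{eq:prod}
  \omega_g\wedge\omega_h=
  \begin{cases}
  \omega_{gh},&\text{if $d(gh)=d(g)+d(h)$;}\\
  0,&\text{otherwise.}
  \end{cases}
  \end{equation}

The form $\omega_g$ spans the top exterior power of the subspace of $V^*$
which corresponds to $V_g$ under $\nu$. Together with \eqref{eq:add}, this
settles the second case, and shows that in the first one
$\vol_g\wedge\vol_h=\lambda\vol_{gh}$ for some $\lambda\neq0$.

To find $\lambda$, give $V_g\times V_h$ the product symplectic form, and
consider the maps
  \[
  \beta=(\pi_g,\pi_h):V_{gh}\to V_g\times V_h,\qquad
  \gamma:V_g\times V_h\to V_{gh},\quad\gamma(x,y)=x+y.
  \]
We compute determinants in symplectic bases. Then $\det\beta=\lambda$, and
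$\det\gamma=\lambda$ as well, because $\gamma$ is the adjoint of $\beta$. Both
$g$ and $h$ preserve $V_{gh}=V_g\oplus V_h$, and on this space
  \[
  g^{-1}(1-gh)=(g^{-1}-1)+(1-h)
  =\gamma\circ\bigl((g^{-1}-1)\times(1-h)\bigr)\circ\beta.
  \]
Taking determinants, we get $\Delta_{gh}=\lambda^2\Delta_g\Delta_h$.

It remains to see that $\lambda>0$. The group $G$ lies in a maximal compact
subgroup of $\Sp(V)$, so it commutes with an antilinear map $J$ such that
$J^2=-1$ and $\nu(x,Jy)$ is a positive definite Hermitian form. Each of $V_g$,
$V_h$ and $V_{gh}$ is $J$-stable, and has a symplectic basis of the form
$x_1,Jx_1,x_2,Jx_2,\dots$. Since $\gamma$ commutes with $J$, its matrix in such
bases lies in a quaternionic group $\GL_m(\mathbb H)\subset\GL_{2m}(\C)$. This
group is connected and the determinant is real on it, hence positive. This
proves \eqref{eq:prod}.

The existence of forms with this multiplication rule is stated in \cite{SA};
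see also \cite[\S8]{SW}. We have given a proof because the scalar factors
matter. The plain powers of $\nu_g$ used in \cite{SA} satisfy \eqref{eq:prod}
only up to non-zero constants: for two distinct transpositions in $S_3$ acting
on $\C^3\oplus\C^{3*}$, one finds $\nu_g\wedge\nu_h=\frac38\nu_{gh}^2$.

\para Fix $g\in G$, and regard $(V^g)^*$ and $V_g^*$ as subspaces of $V^*$.
Choose the basis $(v_i)$ in \eqref{eq:diff} to be the union of a basis of $V^g$
and a basis of $V_g$. If $v_i\in V_g$, then $\xi^i\wedge\omega_g=0$. If
$v_i\in V^g$, then $v_i$ commutes with $g$. Consequently, for
$\alpha\in\Lambda(V^g)^*$ and $u_1,\dots,u_m\in V^g$,
  \begin{equation}\label{eq:key}
  \begin{split}
  &\partial(\alpha\wedge\omega_g\ot u_1\cdots u_m\,g)\\
  &\qquad=\sum_{v_i\in V^g}\ \sum_{j=1}^m\xi^i\wedge\alpha\wedge\omega_g\ot
   u_1\cdots u_{j-1}\,\kappa(v_i,u_j)\,u_{j+1}\cdots u_m\,g.
  \end{split}
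  \end{equation}
In particular, $\partial(\omega_g\ot g)=0$, whatever $c$ may be. By
\eqref{eq:prod}, the elements $\omega_g\ot g$ span a subalgebra of
$\Lambda V^*\ot\sH$ which is $G$-equivariantly isomorphic to $\gr\C G$. Since
taking invariants is exact, we see that
  \[
  Z=\Bigl(\bigoplus_{g\in G}\C\,\omega_g\ot g\Bigr)^G
  \]
is a subalgebra of $C$, made of cocycles and isomorphic to $\gr\Z G$. We
identify these two algebras, and define $\Phi:\gr\Z G\to\HH^\bu(\sH)$ to be the
algebra morphism induced by the inclusion $Z\subset C$.

\para The filtration $W$ of $C$ is exhaustive and bounded below, so its
spectral sequence $(E_r,d_r)$ converges to $H^\bu(C)$; here $d_r$ lowers $w$ by
$r$. The initial term is
  \[
  E_0=\Bigl(\bigoplus_{g\in G}\Lambda V^*\ot SV\,g\Bigr)^G,\qquad
  d_0(\alpha\ot ag)=\sum_i\xi^i\wedge\alpha\ot(v_i-g(v_i))\,a\,g.
  \]
The summand corresponding to $g$ is the tensor product of
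$\Lambda(V^g)^*\ot S(V^g)$, with zero differential, and the Koszul cochain
complex of a basis of $V_g$ in $S(V_g)$. The cohomology of the latter is
spanned by $\omega_g$. Thus $E_1=M^G$, where
  \[
  M=\bigoplus_{g\in G}M_g,\qquad
  M_g=\bigl(\Lambda(V^g)^*\wedge\omega_g\bigr)\ot S(V^g)\,g.
  \]
The class of a $d_0$-cocycle is its image under the projections
$\pr:\Lambda V^*\ot SV\,g\to M_g$ determined by the decompositions
$V=V^g\oplus V_g$. Indeed, these are the identity on $M$ and vanish on the
image of $d_0$.

\para Let $x\in M^G$ have exterior degree $p$ and polynomial degree $m$.
Symmetrizing its polynomial factors, we lift it to an element
$\tilde x\in W_{m-p}C^p$. According to \eqref{eq:key}, $\partial\tilde x$ lies
in
  \[
  (\Lambda^{p+1}V^*\ot\sH_{\leq m-1})^G=W_{m-p-2}C^{p+1}.
  \]
Hence $d_1=0$ and $E_2=M^G$. Moreover, $d_2x$ is obtained by applying $\pr$ to
the symbol of degree $m-1$ of $\partial\tilde x$.

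We now substitute \eqref{eq:rel} in \eqref{eq:key}. This shows that $d_2$ is
the restriction to $M^G$ of a sum $d'+d''$ of two $G$-equivariant operators on
$M$. The first comes from the term $\nu$ of $\kappa$. It preserves each $M_g$,
and is given by
  \[
  d'(\alpha\wedge\omega_g\ot ag)
  =\sum_{v_i\in V^g}\xi^i\wedge\alpha\wedge\omega_g\ot\{v_i,a\}\,g,
  \]
where $\{-,-\}$ is the Poisson bracket defined by $\nu$. The second comes from
the terms $c_s\nu_s(v_i,u_j)s$. The symbol of the contribution of such a term
lies in $\Lambda V^*\ot SV\,sg$, and both $v_i$ and $u_j$ are in $V^g$. By
\eqref{eq:KT},
  \begin{equation}\label{eq:tri}
  d''(M_g)\subset\bigoplus_{d(h)=d(g)+2}M_h.
  \end{equation}

\para By \eqref{eq:tri}, the subspaces $(\bigoplus_{d(g)\geq q}M_g)^G$ form a
finite filtration of $(E_2,d_2)$ by subcomplexes, and the associated graded
complex is $(M^G,d')$. Since $\nu$ is non-degenerate on $V^g$, the operators
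$\{v_i,-\}$ are the partial derivatives with respect to a system of linear
coordinates. Therefore $(M_g,d')$ is a shift of the polynomial de Rham complex
of an affine space, and its cohomology is $\C\,\omega_g\ot g$.

It follows that the inclusion $Z\to(E_2,d_2)$ is a quasi-isomorphism on the
associated graded complexes, and hence is a quasi-isomorphism. Now give $Z$ the
filtration induced by $W$. The inclusion $Z\to C$ then induces an isomorphism on
the terms $E_3$, and so on cohomology. This proves part (i) of theorem
\ref{thm}.

\para The cocycles in $Z^p$ lie in $W_{-p}C^p$, which by \eqref{eq:Wzero} is the
lowest non-zero step of the filtration. We use this to pass to cochains,
following the familiar principle that purity implies formality. Let
  \[
  D'^{\,p}=\{f\in W_{-p}D^p:\ \delta f\in W_{-p-1}D^{p+1},\ \rho f\in Z\}.
  \]
This is a subcomplex of $D$, it contains $1$, and by the Leibniz rule it is
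closed under cup products. From \eqref{eq:Wzero} we get
  \begin{equation}\label{eq:low}
  W_{-p-1}D^p\subset D'^{\,p}\cap\ker\rho.
  \end{equation}
Let $f,f_1,\dots,f_r\in D'$, with $r\geq1$, have degrees adding up to $N$. Then
$f\{f_1,\dots,f_r\}$ belongs to $W_{-N}D^{N-r}$. By \eqref{eq:low}, it lies in
$D'$ and is killed by $\rho$. Thus $D'$ is closed under braces, and
$\rho:D'\to Z$ is a morphism of homotopy Gerstenhaber algebras.

\para\label{p:formal} Let $z\in Z^p$. By \eqref{eq:Wqis}, there is a cocycle
$f\in W_{-p}D^p$ such that $\rho f-z\in\partial(W_{-p}C^{p-1})=0$. Then
$f\in D'^{\,p}$ and $\rho f=z$.

On the other hand, let $f\in D'^{\,p}$ be a cocycle with $\rho f=0$. By
\eqref{eq:Wqis} again, $f=\delta h$ for some $h\in W_{-p}D^{p-1}$, and
$h\in D'$ by \eqref{eq:low}.

We have shown that $\rho:D'\to Z$ is a quasi-isomorphism. So are $Z\to C$ and
$\rho:D\to C$, and therefore so are the inclusions
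$D'\subset D\subset\CC^\bu(\sH)$. This proves part (ii) of theorem \ref{thm}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The spherical subalgebra}
\label{sect:sph}

\para Let $I$ be a proper two-sided ideal of $\sH$, and give $Q=\sH/I$ the
quotient filtration. The left module $\gr Q$ has a finite graded resolution by
modules $(SV\rtimes G)\ot_RY_i$, where the $Y_i$ are finite dimensional
representations of $G$. It lifts to a resolution of $Q$ by the modules
$\sH\ot_RY_i$. Our first aim, reached in \ref{p:trace}, is to show that
  \begin{equation}\label{eq:K0}
  \sum_i(-1)^i[Y_i]\neq0\qquad\text{in $K_0(R)$.}
  \end{equation}
We will then see that this is impossible for $I=\sH e\sH$ if restriction is an
isomorphism on cohomology.

\para Let $\Sigma\subset V^*$ be the support of the $SV$-module $\gr Q$, which
is not empty. Choose $b\in\Sigma$ whose stabilizer $\Gamma$ has minimal order.
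Put $r=[G:\Gamma]$ and $m=\dim V^\Gamma$, and let $V_+$ be the orthogonal
complement of $V^\Gamma$. Points near $b$ have their stabilizers contained in
$\Gamma$. By minimality, $\Sigma$ is contained in $(V^*)^\Gamma$ near $b$, so
  \begin{equation}\label{eq:dim}
  \dim_b\Sigma\leq m.
  \end{equation}

Let $\sH_\hbar$ and $Q_\hbar$ be the Rees algebras of $\sH$ and $Q$; in
$\sH_\hbar$ we have $[x,y]=\hbar^2\kappa(x,y)$. Let
$\mathfrak m\subset\sH_\hbar$ be the preimage of the ideal of $SV\rtimes G$
generated by the elements of $(SV)^G$ vanishing at $b$. We denote
$\mathfrak m$-adic completion by $(-)^\wedge$. The ideal $\mathfrak m$ is
generated by $\hbar$ and finitely many elements central modulo $\hbar$, so it has
the Artin-Rees property \cite[\S4.2]{MR}, and completion is exact on finitely
generated modules. Hence $Q_\hbar^\wedge$ is the quotient of $\sH_\hbar^\wedge$
by a closed ideal, it has no $\hbar$-torsion, and its reduction modulo $\hbar$ is
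$(\gr Q)^\wedge\neq0$.

Let $\cA$ and $\cA_+$ be the Rees algebras of the symplectic reflection algebras
of $(V,\Gamma)$ and $(V_+,\Gamma)$, with parameter $c|_{\cS\cap\Gamma}$, completed
with respect to their gradings. Losev's theorem \cite[Theorem 1.2.1]{Lo}, with
the universal parameters specialized to $(\hbar^2,\hbar^2c)$, states that there
is an isomorphism of topological $\C[[\hbar]]$-algebras
  \begin{equation}\label{eq:losev}
  \sH_\hbar^\wedge\cong\Mat_r(\cA).
  \end{equation}
It identifies $Q_\hbar^\wedge$ with $\Mat_r(\cA/\cJ)$, for a closed ideal $\cJ$
such that $\cA/\cJ$ has no $\hbar$-torsion.

\para As in \cite{Lo}, the ideal $\cJ$ comes from $\cA_+$; we recall why. Let
$u_1,\dots,u_m$ be a basis of $V^\Gamma$. These elements commute with $\cA_+$,
and each $a\in\cA$ is uniquely a series
$\sum_\alpha u_1^{\alpha_1}\cdots u_m^{\alpha_m}a_\alpha$ with
$a_\alpha\in\cA_+$. The partial derivative $\partial_i$ with respect to $u_i$ is
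of the form $\hbar^{-2}[u_i',-]$ with $u_i'\in V^\Gamma$, so it preserves $\cJ$.
Applying the operators $\sum_j(-u_i)^j\partial_i^j/j!$ successively, for
$i=1,\dots,m$, takes $a$ to its constant term. Doing the same with the
derivatives of $a$, we see that $a\in\cJ$ if and only if all the $a_\alpha$ are
in $\cJ$.

Put $\cN=\cA_+/(\cJ\cap\cA_+)$ and $N=\cN/\hbar\cN$, and write $\hat SV$ for the
completion of $SV$ at the origin. Reducing \eqref{eq:losev} modulo $\hbar$, we
get compatible isomorphisms
  \begin{equation}\label{eq:mod}
  (SV\rtimes G)^\wedge\cong\Mat_r(\hat SV\rtimes\Gamma),\qquad
  (\gr Q)^\wedge\cong\Mat_r(N[[u_1,\dots,u_m]]).
  \end{equation}
In particular, $N\neq0$. The center of $(SV\rtimes G)^\wedge$ is the completion
of $(SV)^G$, and by \eqref{eq:dim} the module $(\gr Q)^\wedge$ has Krull
dimension at most $m$ over it. On the other side of \eqref{eq:mod}, the center is
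$(\hat SV_+)^\Gamma[[u_1,\dots,u_m]]$, and the dimension of the same module is
$m$ plus that of $N$ over $(\hat SV_+)^\Gamma$. Therefore $N$ is finite
dimensional. Since $\cN$ is $\hbar$-adically separated and has no
$\hbar$-torsion, it is a free $\C[[\hbar]]$-module of finite non-zero rank.

\para\label{p:trace} For $a\in\cA_+$, let $\tau(a)$ be the trace of left
multiplication by $a$ on $\cN$. The restriction of $\tau$ to $\Gamma$ is the
character of $N$. As $\tau(1)\neq0$, we can choose $g\in\Gamma$ with
$\tau(g)\neq0$ and $d(g)$ as large as possible.

We argue as in \cite{KT} to see that $V_+^g=0$. Otherwise there would be
$x,y\in V_+^g$ with $\nu(x,y)=1$, and \eqref{eq:KT} and the choice of $g$ would
give
  \[
  0=\tau([x,yg])=\tau([x,y]g)
   =\hbar^2\Bigl(\tau(g)+\sum_{s\in\cS\cap\Gamma}c_s\nu_s(x,y)\,\tau(sg)\Bigr)
   =\hbar^2\tau(g),
  \]
which is absurd. Thus $\det(1-g|_{V_+})\,\tau(g)\neq0$.

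Consider the homomorphism $K_0(\hat SV\rtimes\Gamma)\to K_0(\C\Gamma)$ which
takes the class of a finitely generated module $X$ to
$\sum_i(-1)^i[\Tor_i^{\hat SV}(\C,X)]$. For $X=N[[u_1,\dots,u_m]]$, the $\Tor$
groups are computed by the Koszul complex $\Lambda^\bu V_+\ot N$. The character
of the image of $[X]$ therefore takes the non-zero value
$\det(1-g|_{V_+})\,\tau(g)$ at $g$, and so $r[X]\neq0$.

If the sum in \eqref{eq:K0} were zero, then, completing the resolution of
$\gr Q$, we would find that $(\gr Q)^\wedge$ has zero class in
$K_0((SV\rtimes G)^\wedge)$. Under \eqref{eq:mod} and Morita equivalence, that
class is $r[X]$. This contradiction proves \eqref{eq:K0}.

\para\label{p:L} Let $P_p=\sU\ot\sU^{\ot p}\ot e\sH$ be the bar resolution of the
left $\sU$-module $e\sH$. It consists of projective $\sU$-$\sH$-bimodules. Let
$L=\Hom_\sU(P,P)$ be its differential graded algebra of endomorphisms, written on
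the right. The right action of $\sH$ is a morphism of differential graded
algebras $\iota:\sH\to L$.

By adjunction,
$H^\bu(\sH,L)\cong\Ext^\bu_{\sU\ot\sH^{\mathrm{op}}}(e\sH,e\sH)$, and under this
isomorphism $\iota_*:\HH^\bu(\sH)\to H^\bu(\sH,L)$ becomes the map induced by the
exact functor $X\mapsto eX$. Moreover, the functor $Y\mapsto Ye$ induces an
isomorphism
  \[
  \Ext^\bu_{\sU\ot\sH^{\mathrm{op}}}(e\sH,e\sH)\cong\HH^\bu(\sU),
  \]
because $Pe$ is the bar resolution of $\sU$ and
$\Hom_{\sU\ot\sH^{\mathrm{op}}}(P,e\sH)=\Hom_{\sU^e}(Pe,\sU)$. In view of
\ref{p:res}, \emph{the restriction map is identified with
$\iota_*:\HH^\bu(\sH)\to H^\bu(\sH,L)$.}

\para Let $T$ be the cone of $\iota$. Its cohomology is bounded below, since
$H^i(L)=\Ext^i_\sU(e\sH,e\sH)$. The complex $eL=\Hom_\sU(Pe,P)$ computes
$\RHom_\sU(\sU,e\sH)$, so $\iota:e\sH\to eL$ is a quasi-isomorphism. Hence
  \begin{equation}\label{eq:eT}
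  e\,H^i(T)=0\qquad\text{for all $i$.}
  \end{equation}

If $c$ is spherical, \eqref{eq:eT} forces $T$ to be acyclic. By \ref{p:L},
$\res:D\to\CC^\bu(\sU)$ is then a quasi-isomorphism. Using \ref{p:formal}, we get
quasi-isomorphisms of homotopy Gerstenhaber algebras
$\gr\Z G\leftarrow D'\to\CC^\bu(\sU)$, as required.

\para In the rest of this section, we suppose that $c$ is not spherical, and take
$I=\sH e\sH$. The number $k$ in the theorem is the codimension of $\Sigma$. For
$i<k$ we have $\Ext^i_{\gr\sH}(\gr Q,\gr\sH)=0$, and consequently
$\Ext^i_\sH(Q,\sH)=0$. Also, $\RHom_\sH(Q,L)\cong\RHom_\sU(eQ,e\sH)=0$.

If $i$ is the lowest degree in which $T$ has cohomology, \eqref{eq:eT} gives
  \[
  0\neq H^i(T)=\Hom_\sH(Q,H^i(T))=\Ext^i_\sH(Q,T)\cong\Ext^{i+1}_\sH(Q,\sH),
  \]
so that $i\geq k-1$. Thus $H^j(\sH,T)=0$ for $j\leq k-2$, and by \ref{p:L} the
restriction map is bijective in these degrees.

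\para A finitely generated left $\sH$-module $X$ has a finite resolution by
finitely generated projective modules. Therefore
$L\lot_\sH X\cong\RHom_\sU(e\sH,eX)$, and in particular
  \begin{equation}\label{eq:kill}
  eX=0\quad\Longrightarrow\quad L\lot_\sH X=0.
  \end{equation}
Passing to direct limits, we see that \eqref{eq:kill} holds for every module. The
complex $T$ is the direct limit of its truncations $\tau_{\leq j}T$, each of which
has bounded cohomology, killed by $e$. Hence $L\lot_\sH T=0$, and multiplication
$L\lot_\sH L\to L$ is a quasi-isomorphism of $L$-bimodules. Since
$L\lot_{\sH^e}\sH\cong L\lot_{L^e}(L\lot_\sH L)$, it follows that the natural map
  \begin{equation}\label{eq:epi}
  H_\bu(\sH,L)\to\HH_\bu(L)
  \end{equation}
is an isomorphism.

\para\label{p:block} We need the fact, due to Block \cite{Bl}, that
$\HC_{2n}(R)\to\HC_{2n}(\sH)$ is injective. The argument is short. Filter the
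cyclic complex of $\sH$ by total degree. The part of degree $0$ is the cyclic
complex of $R$, and the other graded pieces are the components of positive weight
of the cyclic complex of $SV\rtimes G$. In positive weight, the cyclic homology
$\HC_j$ of a graded algebra embeds in $\HH_{j+1}$, by Goodwillie's theorem
\cite[\S4.1]{Loday}. For $SV\rtimes G$, the latter group vanishes when $j\geq2n$,
since $\gr K$ has length $2n$. The quotient of the cyclic complex of $\sH$ by that
of $R$ is thus exact in degrees at least $2n$, and the claim follows.

\para Suppose that the restriction map is an isomorphism. By \ref{p:L},
\eqref{eq:dual} and \eqref{eq:epi}, the morphism $\iota$ induces an isomorphism
$\HH_\bu(\sH)\to\HH_\bu(L)$, and therefore also an isomorphism on cyclic homology.
With \ref{p:block}, we find that $\HC_{2n}(R)\to\HC_{2n}(L)$ is injective.

For each differential graded algebra there is a natural Chern character from the
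Grothendieck group $K_0$ of its perfect modules to $\HC_{2n}$; see \cite[\S5]{Ke}.
For the semisimple algebra $R$ this map is injective. By naturality,
$K_0(R)\to K_0(L)$ is injective. But this homomorphism takes the non-zero element
\eqref{eq:K0} to
  \[
  \sum_i(-1)^i[L\ot_RY_i]=[L\lot_\sH Q],
  \]
which is zero by \eqref{eq:kill}. The restriction map is therefore not an
isomorphism, and the proof of theorem \ref{thm} is complete.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Some consequences and examples}

\para By the theorem and \eqref{eq:dual}, the dimension of $\HH_j(\sH_c)$ is the
number of conjugacy classes of elements $g\in G$ with $\dim V^g=j$, for all $j$
and all $c$. The case $c=0$ is the result of \cite{AFLS}, and the case $j=0$ is
the count of traces in \cite{KT}. As the homology is concentrated in even degrees,
Connes' exact sequence gives
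$\HC_j(\sH_c)\cong\bigoplus_{i\geq0}\HH_{j-2i}(\sH_c)$.

\para For every $c$ we have $\HH^1(\sH_c)=0$, so all derivations of $\sH_c$ are
inner. Varying $c$ in a direction $c'$ gives a first order deformation whose class
is represented in $C^2$ by $\sum_{s\in\cS}c'_s\,\nu_s\ot s$. These elements make
up $Z^2$. Thus the Kodaira-Spencer map of the family $(\sH_c)$ is bijective at
every point of the parameter space.

\para Let $G=S_n$ act on $\C^n\oplus\C^{n*}$. Then $c$ is a number, and $\sH_c$ is
the rational Cherednik algebra in which $[y_i,x_j]=-\frac c2\,s_{ij}$ for
$i\neq j$. The description of $\gr\Z S_n$ by symmetric functions recalled in
\cite[\S4]{SA} now applies to $\HH^\bu(\sH_c)$ for all $c$, including the rational
values at which $\sH_c$ is not simple.

The non-spherical values are $c=2a/m$ with $a$ and $m$ integers such that
$1\leq a<m\leq n$; see \cite{DG} and \cite[\S5.2]{E}. These are exactly the values
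for which $\gr\Z S_n\to\HH^\bu(\sU_c)$ fails to be an isomorphism.

\para The term $\nu$ cannot be dropped from \eqref{eq:rel}. Without it one obtains
the algebras $\sH_{0,c}$ of \cite{EG}, whose center is infinite dimensional. Since
$\sH_{t,c}\cong\sH_{c/t}$ for $t\neq0$, we conclude that, in the notation of that
paper, $\HH^\bu(\sH_{t,c})\cong\gr\Z G$ if and only if $t\neq0$.

\para In \cite{SA} the ground field is any algebraically closed field of
characteristic zero. Parts (i) and (ii) of theorem \ref{thm}, and the assertions
of (iii) for spherical $c$, hold in that generality. Their proofs use the complex
numbers only to choose the square roots in \ref{p:omega}. That step involves only
$G$ and $(V,\nu)$, which are defined over a countable algebraically closed
subfield, and such a field embeds in $\C$.

\end{document}
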